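\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\Mgbar}{\overline{\mathcal M}_g}
\newcommand{\Tg}{\mathcal T_g}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title[Barth--Lefschetz theorems for moduli of curves]{Barth--Lefschetz theorems for the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every subvariety of codimension at most $(g-3)/12$ in the moduli space of smooth genus $g$ curves has connected preimage in Teichm\"uller space. Its fundamental group therefore maps onto the mapping class group, and if the subvariety is normal, its monodromy group is the whole mapping class group. No genericity or complete intersection hypothesis is made, and the bound is optimal up to the constant. We also prove that two subvarieties must meet when their codimensions add up to at most $(g-1)/3$. The proofs combine the Madsen--Weiss theorem with the fact, established here, that a nonzero effective cycle of codimension at most $g-2$ has a nonzero cohomology class.

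\vspace{0.2cm}
\noindent 2020 MSC Classification: 14H10, 14F35 (Primary), 32G15, 57K20, 14C25 (Secondary).

\vspace{0.2cm}
\noindent Keywords: Moduli space of curves, mapping class group, monodromy, connectedness theorems, stable cohomology, Hodge bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements}

\subsection{Motivation}
The monodromy group of an algebraic family of smooth curves is a subgroup of the mapping class group. Eyssidieux and Funar \cite{EF} call such subgroups \emph{algebro-geometric} when the base is a curve. They prove that, for non-isotrivial families, these subgroups have infinite image in most Reshetikhin--Turaev representations and, in genus at least $3$, in every finite rank unitary representation with infinite image. Thus one modulus is enough to make the monodromy infinite. We ask how many moduli force it to be the entire mapping class group.

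In projective spaces and abelian varieties, subvarieties of small codimension are governed by the theorems of Barth \cite{Ba}, Fulton and Hansen \cite{FH} and Debarre \cite{Deb}. Their proofs use a transitive group action or the positivity of normal bundles. The moduli space of curves offers neither, and it is not compact. The Lefschetz theorem of Goresky and MacPherson \cite{GM} does apply to it, but for a non-compact linear section which is not generic it only describes a neighbourhood of the section. This is a real restriction: the hyperelliptic locus in genus $3$ is a smooth ample divisor whose monodromy group has infinite index.

The closest earlier result known to us is due to Hain \cite{Ha}. For an arbitrary irreducible divisor and $g\ge3$, he shows that the monodromy on the homology of the curves has open closure in $\mathrm{Sp}_{2g}(\widehat\Z)$. Luo and Watanabe \cite{LuW} recently obtained Zariski density for divisors in positive characteristic. Both results concern codimension one and the symplectic representation. Here we work with the mapping class group itself, in a range of codimensions which grows linearly with the genus.

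\subsection{Definitions}
We work over $\C$, with $g\geq3$, and cohomology has rational coefficients. Let $\Gamma=\Mod(\Sigma_g)$ be the mapping class group of the closed oriented surface $\Sigma_g$, let $\Tg$ be its Teichm\"uller space, and let $\Mg=[\Tg/\Gamma]$ be the moduli stack. Fundamental groups are taken in the sense of stacks, so $\pi_1(\Mg)=\Gamma$ and $H^*(\Mg)=H^*(\Gamma)$. The Chern classes of the Hodge bundle are denoted by $\lambda_i$, and $\lambda=\lambda_1$.

A \emph{subvariety} of $\Mg$ is a nonempty reduced closed algebraic substack. It may be reducible, in which case its \emph{codimension} is the largest codimension of a component. Smoothness, normality and local branches are read on the preimage in $\Tg$.

The \emph{monodromy group} of an irreducible subvariety $Z$ is the image in $\Gamma$ of the fundamental group of its normalization. The curves with nontrivial automorphisms form a locus of codimension $g-2$. So if $Z$ has smaller codimension, it contains a smooth quasi-projective variety $U$ as a dense open subset. The monodromy group is then also the image of $\pi_1(U)$, and by \cite{GM} that of $\pi_1(B)$ for a general linear curve section $B$ of $U$. In particular it is an algebro-geometric subgroup.

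A finite (hence representable) morphism $f:X\to\Mg$ has \emph{at most $m$ sheets} if each fibre of $X\times_{\Mg}\Tg\to\Tg$ has at most $m$ points.

\subsection{Subvarieties of small codimension}
Our main result is:

\begin{theoi}\label{main}
Let $c\geq1$ and $g\geq12c+3$, and let $Z\subset\Mg$ be a subvariety of codimension at most $c$. Then the preimage of $Z$ in $\Tg$ is connected. Equivalently, $Z$ is connected and $\pi_1(Z)\to\Gamma$ is surjective. If $Z$ is normal, then it is irreducible and its monodromy group is $\Gamma$.
\end{theoi}

As far as we know this is new even for $c=1$. The hyperelliptic locus is smooth of codimension $g-2$ and has a proper monodromy group, so only the constant can be improved.

The theorem covers singular loci which are not given as complete intersections. For example, each component of a Brill--Noether locus with Brill--Noether number $\rho<0$ has codimension at most $-\rho$, by \cite{St}. Such a locus, when nonempty, therefore has connected preimage in $\Tg$ as soon as $g\geq3-12\rho$.

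\begin{coroi}\label{covers}
Let $Z$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The preimage of $Z$ in any connected finite \'etale cover of $\Mg$ is connected. It is irreducible if $Z$ is normal.
\item If $Z$ is normal and $p\geq5$ is prime, then the image of its monodromy group under the $SO(3)$ Reshetikhin--Turaev representation of level $p$ is dense in the projective unitary group.
\end{enumerate}
\end{coroi}

For these algebro-geometric subgroups, the second assertion identifies the Zariski closure which \cite{EF} shows to be semi-simple of positive dimension.

\subsection{Finite maps}
Theorem \ref{main} rests on the case $m=1$ of the following statement.

\begin{theoi}\label{finite}
Let $c,m\geq1$ and $g\geq3(m+1)^2c+m+2$. Let $X$ be a connected algebraic stack with $\dim X\geq3g-3-c$, and let $f:X\to\Mg$ be a finite morphism with at most $m$ sheets. Then $f_*:\pi_1(X)\to\Gamma$ is surjective.
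\end{theoi}

\begin{coroi}\label{branches}
Let $c,m,g$ be as in Theorem \ref{finite}. If an irreducible subvariety of codimension at most $c$ has a proper monodromy group, then it has more than $m$ local branches at some point.
\end{coroi}

Some bound on the number of sheets is necessary, as is shown by finite \'etale covers and by the normalization of the theta-null divisor.

\subsection{Intersections and cycle classes}
The next statement is a B\'ezout theorem for the open moduli space. For two divisors in $\Mgbar$, see \cite[Theorem 2.1]{BP}.

\begin{theoi}\label{bezout}
Let $Z_1,\dots,Z_k\subset\Mg$ be subvarieties of codimensions $c_1,\dots,c_k$. If $c_1+\dots+c_k\leq(g-1)/3$, then $Z_1\cap\dots\cap Z_k\neq\emptyset$.
\end{theoi}

Again the order of growth is optimal, since two fibres of a nonconstant function on the affine hyperelliptic locus are disjoint and have codimension $g-1$. The input from algebraic geometry in all these results is the following.

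\begin{theoi}\label{nonzero}
Let $\xi$ be a nonzero effective algebraic cycle of codimension $c\leq g-2$ on $\Mg$. Then $[\xi]\,\lambda^{g-2-c}\neq0$ in $H^{2g-4}(\Mg)$. In particular $[\xi]\neq0$.
\end{theoi}

The bound $g-2$ is sharp. Indeed $\lambda^{g-1}=0$ on $\Mg$ by Looijenga \cite{Lo}, so an intersection of $g-1$ general ample divisors is homologically trivial.

\subsection{Subvarieties with arbitrary singularities}
With no assumption on the branches, the monodromy group is still large. For a compact subsurface $S\subset\Sigma_g$ with connected boundary, write $S'$ for the complementary subsurface and $\Gamma(S)\subset\Gamma$ for the group of mapping classes supported in $S$.

\begin{theoi}\label{general}
Let $H$ be the monodromy group of an irreducible subvariety of codimension $c\leq g-2$.
\begin{enumerate}
\item The class $\lambda^{g-2-c}$ restricts nontrivially to $H$. Hence $H$ has virtual cohomological dimension at least $2(g-2-c)$.
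\item The restriction $H^k(\Gamma)\to H^k(H)$ is injective when $3(k+2c)\leq2g-2$.
\item Suppose that $g\geq3c+2$ and that $S$ has genus $3c+1$. After replacing $H$ by a conjugate, there is a finite index subgroup $\Lambda\subset\Gamma(S')$ such that every element of $\Lambda$ is the restriction to $S'$ of an element of $H\cap\Gamma(S)\Gamma(S')$.
\end{enumerate}
\end{theoi}

\subsection{Degree one cohomology}
We also obtain the analogue of Barth's theorem in degree one.

\begin{theoi}\label{barth}
If $Z\subset\Mg$ is a smooth irreducible subvariety of codimension $c$ and $g\geq6c+4$, then $H^1(Z)=0$.
\end{theoi}

\begin{rem}
We do not prove that the monodromy group of an irreducible subvariety of small codimension has finite index when the number of branches is arbitrary. Hain's theorem, which needs no such bound, is therefore not contained in ours. Nor do we decide the arithmeticity question raised in \cite{EF}. For the subgroups of Corollary \ref{covers}(2), that question becomes the same as for $\Gamma$.
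\end{rem}

\section{Proof of Theorem \ref{finite}}\label{sec:finite}

The group $\Gamma$ acts transitively on the set $\Omega$ of components of $X\times_{\Mg}\Tg$, and we must show that $\Omega$ is a point. On restriction to a subgroup of $\Gamma$, the class of a cycle in $X$ splits into contributions from the orbits of that subgroup in $\Omega$. Since stable cohomology has no zero divisors, at most $m$ orbits contribute. Comparing them for disjoint subsurfaces produces two commuting transitive subgroups, and this forces the action to be trivial. We use Theorem \ref{nonzero} here and postpone its proof to Section \ref{sec:nonzero}.

\subsection{Subsurface groups}
All subsurfaces below are compact, with connected boundary and genus between $1$ and $g-1$. We use the following standard facts \cite{FM,PR}. The group $\Gamma(S)$ is the mapping class group of $S$ relative to its boundary. It is torsion-free and commutes with $\Gamma(S')$. If $S_0,\dots,S_m$ are disjoint and their complement has positive genus, then the groups $\Gamma(S_i)$ generate their direct product. Moreover, by Berrick, Gebhardt and Paris \cite{BGP}, if $S$ has genus $h\geq3$ then every proper subgroup of $\Gamma(S)$ has index at least $2^{h-1}(2^h-1)$.

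\begin{lem}\label{groups}
Let $S_0,S_1$ be disjoint subsurfaces whose complement has positive genus.
\begin{enumerate}
\item The groups $\Gamma(S_0')$ and $\Gamma(S_1')$ generate $\Gamma$.
\item If $\Gamma$ acts on a set $\Omega$ and both $\Gamma(S_0)$ and $\Gamma(S_1)$ are transitive, then $\Omega$ is a point.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Arrange the handles of $\Sigma_g$ in a row, with those of $S_0$ first and those of $S_1$ last. At least one handle lies in between. Each Lickorish curve meets one handle or two consecutive handles, so it is disjoint from $S_0$ or from $S_1$. The twists along these curves generate $\Gamma$.

(2) Choose simple closed curves $a,b$ in the complement of $S_0\cup S_1$ which meet exactly once. Fix $\omega\in\Omega$ and choose $\psi\in\Gamma(S_1)$ with $\psi\omega=T_a\omega$. Both $\psi$ and $T_a$ commute with the transitive group $\Gamma(S_0)$, so they induce the same permutation of $\Omega$. Since $T_b$ commutes with $\psi$, the permutations induced by $T_a$ and $T_b$ commute. By the braid relation they are equal.

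All pairs of curves meeting once are equivalent under $\Gamma$, and any two Lickorish curves are joined by a chain of such pairs. So all the Lickorish twists induce the same permutation, and $\Gamma$ acts through a cyclic group. As $\Gamma$ is perfect, the action is trivial. It is also transitive.
\end{proof}

Let $R=\Q[\kappa_1,\kappa_2,\dots]$, with $\deg\kappa_i=2i$, be the polynomial ring on the Miller--Morita--Mumford classes. We need the Madsen--Weiss theorem \cite{MW} together with Harer stability, in the range due to Boldsen and Randal-Williams (see \cite[Theorems 1.1 and 1.2]{Wa}).

\begin{prop}\label{stable}
The ring homomorphism $R\to H^*(\Gamma)$ is bijective in the degrees $k$ with $3k\leq2g-2$. If $S$ has genus $h$, then the composition $R\to H^*(\Gamma)\to H^*(\Gamma(S))$ is bijective in the degrees $k$ with $3k\leq2h-2$.
\end{prop}

\subsection{Splitting a cycle class along orbits}\label{splitting}
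Let $f:X\to\Mg$ be finite, with $X$ connected, and put $\widetilde X=X\times_{\Mg}\Tg$. This is a complex space with a $\Gamma$-action and a finite equivariant map to $\Tg$. The action of $\Gamma$ on $\Omega=\pi_0(\widetilde X)$ is transitive, and its stabilizers are the conjugates of $f_*\pi_1(X)$.

Fix an irreducible closed substack $X_0\subset X$ of dimension $3g-3-c$, with $c\leq g-2$. Let $\zeta\in H^{2c}(\Gamma)$ be the class of the effective cycle $f_*[X_0]$. By Theorem \ref{nonzero}, $\zeta\neq0$.

Let $A\subset\Gamma$ be a torsion-free subgroup. It acts freely on $\Tg$, so $M_A=\Tg/A$ is a complex manifold and $H^*(M_A)=H^*(A)$. The map
\[
f_A:X_A=\widetilde X/A\longrightarrow M_A
\]
is finite and has the same fibres as $\widetilde X\to\Tg$. The components of $X_A$ correspond to the orbits of $A$ in $\Omega$.

For an $A$-invariant subset $O\subset\Omega$, let $X_A(O)$ be the corresponding union of components. Take the part of the preimage of $X_0$ which lies in $X_A(O)$, and push its fundamental cycle forward by $f_A$. This gives an analytic cycle of codimension $c$ on $M_A$, whose class we denote by
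\[
z_A(O)\in H^{2c}(A).
\]
We call an $A$-orbit $O$ \emph{essential} if $z_A(O)\neq0$.

\begin{lem}\label{classes}
These classes have the following properties.
\begin{enumerate}
\item $z_A(\Omega)=\zeta|_A$, and $z_A(O)|_{B}=z_{B}(O)$ for every subgroup $B\subset A$.
\item If $\gamma\in\Gamma$ centralizes $A$, then $z_A(\gamma O)=z_A(O)$.
\item If $H^{2c}(A)$ is finite dimensional, then there are finitely many essential orbits, and the sum of their classes is $\zeta|_A$.
\item If $f$ has at most $m$ sheets and $O_0,\dots,O_m$ are distinct orbits, then $z_A(O_0)\cdots z_A(O_m)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Cycle classes commute with pull-back along the coverings $M_B\to M_A\to\Mg$.

(2) The element $\gamma$ induces an automorphism of $M_A$ taking the cycle of $O$ to the cycle of $\gamma O$. Its action on $H^*(A)$ is induced by conjugation by $\gamma$, hence is trivial.

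(3) Choose a relatively compact open set $U\subset M_A$ containing cycles which span $H_{2c}(M_A)$. Then $H^{2c}(M_A)\to H^{2c}(U)$ is injective. As $f_A$ is proper, only finitely many components of $X_A$ meet $f_A^{-1}(U)$. The cycles of the other orbits miss $U$, so their classes vanish. On $U$, the cycle of $\Omega$ is the sum of the finitely many remaining cycles.

(4) The class $z_A(O_i)$ vanishes on the open set $U_i=M_A\setminus f_A(X_A(O_i))$. A point lying in no $U_i$ would have $m+1$ preimages, so the $U_i$ cover $M_A$. Each $z_A(O_i)$ lifts to $H^{2c}(M_A,U_i)$. Their product thus lifts to the cohomology of the pair $(M_A,U_0\cup\dots\cup U_m)$, which is zero.
\end{proof}

\subsection{Conclusion of the proof}
Put $h=3(m+1)c+1$, so that the hypothesis reads $g\geq(m+1)h+1$. Choose disjoint subsurfaces $S_0,\dots,S_m$ of genus $h$. Their complement has positive genus. Set
\[
\Gamma_i=\Gamma(S_i),\qquad \Gamma_i'=\Gamma(S_i'),\qquad P=\Gamma_0\times\dots\times\Gamma_m\subset\Gamma.
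\]

\begin{lem}\label{few}
Each of the groups $\Gamma_0,\dots,\Gamma_m,P$ has at most $m$ essential orbits, and each $\Gamma_i$ has at least one.
\end{lem}

\begin{proof}
We have $3\cdot2(m+1)c=2h-2$. By Proposition \ref{stable} and the K\"unneth formula, the ring homomorphisms $R\to H^*(\Gamma_i)$ and $R^{\otimes(m+1)}\to H^*(P)$ are bijective in degrees at most $2(m+1)c$. Their sources are polynomial rings. Hence, for each of these groups, a product of $m+1$ nonzero classes of degree $2c$ is nonzero. The upper bound now follows from Lemma \ref{classes}(4).

By Proposition \ref{stable} again, $H^{2c}(\Gamma)\to H^{2c}(\Gamma_i)$ is an isomorphism of finite dimensional spaces. So $\zeta|_{\Gamma_i}\neq0$, and Lemma \ref{classes}(3) gives an essential orbit.
\end{proof}

\begin{lem}\label{invariant}
An essential $\Gamma_i$-orbit $O$ is invariant under $\Gamma_i'$, and it is an essential $P$-orbit.
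\end{lem}

\begin{proof}
By Lemma \ref{classes}(2), the group $\Gamma_i'$ permutes the essential $\Gamma_i$-orbits, of which there are at most $m$. The surface $S_i'$ has genus at least $mh+1$, so $\Gamma_i'$ has no proper subgroup of index at most $m$. Thus $\Gamma_i'$ preserves $O$.

Since $\Gamma_j\subset\Gamma_i'$ for $j\neq i$, the set $O$ is a $P$-orbit. It is essential because $z_P(O)$ restricts to $z_{\Gamma_i}(O)\neq0$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{finite}]
For each $i$ choose an essential $\Gamma_i$-orbit $O_i$. By Lemma \ref{invariant} these $m+1$ sets are essential $P$-orbits. By Lemma \ref{few} two of them coincide, say $O_0=O_1=O$.

The set $O$ is invariant under $\Gamma_0'$ and under $\Gamma_1'$, hence under $\Gamma$ by Lemma \ref{groups}(1). As $\Gamma$ is transitive, $O=\Omega$. So $\Gamma_0$ and $\Gamma_1$ are both transitive on $\Omega$, and Lemma \ref{groups}(2) shows that $\Omega$ is a point. This means that $f_*\pi_1(X)=\Gamma$.
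\end{proof}

\section{Proof of Theorem \ref{nonzero}}\label{sec:nonzero}

We pair the closure of the cycle with $\lambda_g\lambda_{g-1}$, the class which Faber \cite{Fa} used to evaluate tautological classes on $\Mg$. The point is that this class is strictly positive on every subvariety of dimension $2g-1$, which we check on Chern forms. Pointwise study of the Chern forms of the Hodge bundle is also the method of Keel and Sadun \cite{KS}, who applied it to compact subvarieties of $\mathcal A_g$.

\subsection{Pencils of differentials}
Let $C$ be a smooth curve with canonical divisor $K$. We identify the cotangent space of $\Tg$ at $C$ with $H^0(2K)$. A subspace $V$ of the tangent space, of dimension $2g-1$, will be called \emph{good} if there are nonzero $u,v\in H^0(K)$ such that
\[
u\,H^0(K)+v\,H^0(K)\subset H^0(2K)
\]
maps onto $V^*$.

\begin{lem}\label{good}
If $Z\subset\Mg$ is irreducible of dimension $2g-1$, then its tangent space at a general point $C$ is good.
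\end{lem}

\begin{proof}
Suppose first that the general point is hyperelliptic, say $C:y^2=F(x)$. Then $Z$ is the hyperelliptic locus. Its cotangent space is the invariant part of $H^0(2K)$, with basis $x^j\,dx^2/y^2$ for $0\leq j\leq2g-2$. We can take $u=dx/y$ and $v=x^{g-1}dx/y$.

Suppose now that $C$ is not hyperelliptic, and let $N\subset H^0(2K)$ be the conormal space, of dimension $g-2$. Let $D$ be a general effective divisor of degree $g-2$. General points impose independent conditions on $N$, so
\[
N\cap H^0(2K-D)=0 .
\]
By the general position theorem for the canonical curve \cite[Chapter III]{ACGH}, we have $h^0(D)=1$ and $|K-D|$ is a pencil without base points. Let $u,v$ be a basis of $H^0(K-D)$. The base-point-free pencil trick identifies the kernel of
\[
H^0(K-D)\otimes H^0(K)\longrightarrow H^0(2K-D)
\]
with $H^0(D)$. The image thus has dimension $2g-1$. It meets $N$ trivially, so it maps isomorphically onto $H^0(2K)/N$.
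\end{proof}

\subsection{Chern forms of the Hodge bundle}
Let $c_r$ be the $r$-th Chern form of the Hodge bundle for the Hodge metric.

\begin{lem}\label{forms}
The form $c_g\wedge c_{g-1}$ is nonnegative on every complex tangent subspace $V$ of dimension $2g-1$. It is positive if $V$ is good.
\end{lem}

\begin{proof}
Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of $H^0(K)$, and regard $\eta_{jk}=\omega_j\omega_k\in H^0(2K)$ as a covector of type $(1,0)$. By Griffiths' curvature formula \cite{Gr}, there is a constant $a>0$ such that $c_r$ is $a^r$ times the sum of the principal $r\times r$ minors of the matrix
\[
\Theta_{jl}=\sqrt{-1}\,\sum_k\eta_{jk}\wedge\overline{\eta_{lk}} .
\]
For $u=\sum_ku_k\omega_k$ put
\[
\eta_j(u)=\omega_ju=\sum_ku_k\eta_{jk},\qquad
\theta_j(u)=\sqrt{-1}\,\eta_j(u)\wedge\overline{\eta_j(u)} .
\]
Let the $u_k$ be independent standard complex Gaussian variables. Wick's formula reads
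\[
\mathbf E\,[u_{k_1}\cdots u_{k_r}\bar u_{l_1}\cdots\bar u_{l_r}]
=\sum_{\sigma\in\mathfrak S_r}\prod_{s=1}^r\delta_{k_s,l_{\sigma(s)}} .
\]
Apply it to a product of the forms $\theta_j(u)$. Reordering the antiholomorphic factors in the term of $\sigma$ introduces the sign of $\sigma$. So for every $J\subset\{1,\dots,g\}$,
\[
\mathbf E\Big[\bigwedge_{j\in J}\theta_j(u)\Big]=\det(\Theta_{jl})_{j,l\in J}.
\]
With $u$ and $v$ independent, we obtain
\[
c_g\wedge c_{g-1}=a^{2g-1}\sum_{l=1}^g\mathbf E\,[\Psi_l(u,v)],
\qquad
\Psi_l(u,v)=\bigwedge_{j=1}^g\theta_j(u)\wedge\bigwedge_{j\neq l}\theta_j(v).
\]
On $V$ each $\Psi_l(u,v)$ is nonnegative. It is positive exactly when the $2g-1$ covectors $\eta_j(u)$, $1\leq j\leq g$, and $\eta_j(v)$, $j\neq l$, span $V^*$.

If $V$ is good, choose $u,v$ as in the definition, so that the $2g$ covectors $\eta_j(u),\eta_j(v)$ span $V^*$. They satisfy
\[
\sum_ju_j\,\eta_j(v)=uv=\sum_jv_j\,\eta_j(u).
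\]
We may therefore omit $\eta_l(v)$ for any $l$ with $u_l\neq0$. Then $\Psi_l$ is positive on $V$ for all pairs near $(u,v)$, and its expectation is positive.
\end{proof}

\begin{prop}\label{positive}
If $Z\subset\Mg$ is irreducible of dimension $2g-1$, with closure $\overline Z$ in $\Mgbar$, then $\int_{\overline Z}\lambda_g\lambda_{g-1}>0$.
\end{prop}

\begin{proof}
Choose a smooth projective variety $W$ and a generically finite surjection $W\to\overline Z$ such that the preimage $W^\circ$ of $Z$ is the complement of a simple normal crossing divisor. The family of stable curves over $W$ has unipotent local monodromy, and its Hodge bundle is the canonical extension of the Hodge bundle over $W^\circ$. In this situation, a polynomial of top degree in the Chern forms of the Hodge metric is integrable on $W^\circ$, and its integral is the corresponding Chern number of the extension. This is due to Cattani, Kaplan and Schmid \cite[Corollary 5.23]{CKS} and Koll\'ar \cite[Theorem 5.1]{Ko}. Thus
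\[
\int_W\lambda_g\lambda_{g-1}=\int_{W^\circ}c_g\wedge c_{g-1}.
\]
By Lemmas \ref{good} and \ref{forms}, the integrand is nonnegative and is positive at a general point.
\end{proof}

\subsection{Conclusion of the proof}
We recall why $\lambda_g\lambda_{g-1}$ vanishes on the normalization of each boundary divisor \cite{Fa}. Over $\Delta_0$ the Hodge bundle has a trivial quotient, so $\lambda_g=0$. Over $\Delta_h$, with $h\geq1$, it is the sum of Hodge bundles of ranks $h$ and $g-h$. Each term of $\lambda_g\lambda_{g-1}$ then contains the square of the top Chern class of a summand, which is zero by Mumford's relation \cite{Mu}.

By Deligne \cite[Corollaire 8.2.8]{De}, the kernel of $H^*(\Mgbar)\to H^*(\Mg)$ is spanned by Gysin images from these normalizations. The projection formula gives
\begin{equation}\label{boundary}
\int_{\Mgbar}\alpha\,\lambda_g\lambda_{g-1}=0
\quad\text{for all }\alpha\in H^{2g-4}(\Mgbar)\text{ with }\alpha|_{\Mg}=0 .
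\end{equation}

Let $L$ be a multiple of the ample class $12\lambda-\delta$ \cite{CH} which is very ample on the coarse space. Its restriction to $\Mg$ is a positive multiple of $\lambda$. Intersect the closure $\overline\xi$ with $g-2-c$ general members of $|L|$. The result is a nonzero effective cycle of dimension $2g-1$ with no component in the boundary. By Proposition \ref{positive},
\[
\int_{\Mgbar}[\overline\xi]\,L^{g-2-c}\,\lambda_g\lambda_{g-1}>0 .
\]
By \eqref{boundary}, the class $[\overline\xi]\,L^{g-2-c}$ does not vanish on $\Mg$. This proves Theorem \ref{nonzero}. \qed

\section{Proofs of Theorems \ref{bezout} and \ref{main} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{bezout}]
We may replace each $Z_i$ by a component of codimension $c_i$. The classes $[Z_i]$ are nonzero by Theorem \ref{nonzero}. Their product has degree $2(c_1+\dots+c_k)\leq(2g-2)/3$. By Proposition \ref{stable} it can be computed in the polynomial ring $R$, so it is nonzero. If the $Z_i$ had no common point, their complements would cover $\Mg$, and the product would vanish as in Lemma \ref{classes}(4).
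\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $2c\leq(g-1)/3$, any two components of $Z$ meet by Theorem \ref{bezout}. So $Z$ is connected. The inclusion $Z\to\Mg$ is finite with one sheet, and for $m=1$ the bound in Theorem \ref{finite} is $g\geq12c+3$. Hence $\pi_1(Z)\to\Gamma$ is surjective, and the preimage of $Z$ in $\Tg$ is connected. A connected normal subvariety is irreducible and is its own normalization, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
The preimage of $Z$ in a connected cover is a quotient of its preimage in $\Tg$, hence is connected. It is normal when $Z$ is. For (2), the monodromy group is $\Gamma$, whose image is dense by Larsen and Wang \cite{LaW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{branches}]
The points in a fibre of the normalization correspond to the local branches. Apply Theorem \ref{finite} to the normalization.
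\end{proof}

\section{Proof of Theorem \ref{general}}

Let $f:X\to\Mg$ be the normalization of the subvariety. We use the notation of Section \ref{splitting} with $X_0=X$.

Suppose that $\alpha\in H^k(\Gamma)$ restricts to zero on $H$. The map $f$ lifts to $[\Tg/H]$, so $f^*\alpha=0$. The projection formula in Borel--Moore homology then gives $\alpha\,\zeta=0$. For $\alpha=\lambda^{g-2-c}$ this would contradict Theorem \ref{nonzero}. Since rational cohomology injects on passing to a finite index subgroup, this proves (1). If $3(k+2c)\leq2g-2$, then $\alpha\,\zeta=0$ and $\zeta\neq0$ imply $\alpha=0$ by Proposition \ref{stable}. This proves (2).

For (3), Proposition \ref{stable} shows that $H^{2c}(\Gamma(S))$ is finite dimensional and that $\zeta|_{\Gamma(S)}\neq0$. By Lemma \ref{classes}(2) and (3), the essential $\Gamma(S)$-orbits form a nonempty finite set, which is permuted by $\Gamma(S')$. Let $\Gamma(S)\omega$ be one of them, and let $\Lambda\subset\Gamma(S')$ be its stabilizer, a subgroup of finite index. Conjugate $H$ so that it is the stabilizer of $\omega$. For each $\phi\in\Lambda$ there is $\psi\in\Gamma(S)$ with $\psi\phi\,\omega=\omega$, and $\psi\phi$ is the required element of $H$. \qed

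\section{Proof of Theorem \ref{barth}}

Let $i:Z\to\Mg$ be the inclusion and put $\zeta=[Z]$. The hypothesis says that the degree $4c+2$ lies in the range of Proposition \ref{stable}. Assume that $H^1(Z)\neq0$.

\begin{lem}\label{albanese}
There is a nonzero effective divisor $E$ on $Z$ whose class is a (possibly empty) sum of products of classes in $H^1(Z)$.
\end{lem}

\begin{proof}
The curves without automorphisms form a smooth quasi-projective open subset $U\subset Z$, whose complement has codimension at least $g-2-c\geq2$. Thus $H^k(Z)=H^k(U)$ for $k\leq2$. It suffices to find the divisor on $U$ and take its closure.

The quasi-Albanese map from $U$ to a semi-abelian variety $G$ induces an isomorphism on $H^1$, so $G\neq0$. If $G$ has a nonzero abelian quotient $Q$, the map $U\to Q$ is nonconstant. Pull back an effective divisor of $Q$ which meets the image without containing it. Since $H^2(Q)=\Lambda^2H^1(Q)$, the class of the pull-back has the required form. Otherwise $G$ is a torus, and $U$ carries a nonconstant regular function. A nonempty fibre of this function is an effective divisor with class zero.
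\end{proof}

Let $u,v\in H^1(Z)$. The ring $R$ is zero in odd degrees, so $i_*u\in H^{2c+1}(\Mg)$ vanishes. As $Z$ is smooth, the self-intersection formula gives $i^*i_*u=u\cdot i^*\zeta$. Hence
\[
\zeta\cdot i_*(uv)=i_*(i^*\zeta\cdot u\,v)=i_*(i^*i_*u\cdot v)=0 .
\]
Therefore $\zeta\cdot i_*[E]=0$. Both factors are nonzero by Theorem \ref{nonzero}, and their product has degree $4c+2$. This contradicts Proposition \ref{stable}. \qed

\end{document}
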